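\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf Second order estimates without bisectional curvature, and the bi-Lipschitz type of singular K\"ahler-Einstein metrics}
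\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

In his solution of the Calabi conjecture, Yau \cite{Yau} proved that a K\"ahler metric $\omega'=\omega+\ddb u$ is uniformly equivalent to $\omega$ once $u$ and the ratio of the volume forms are suitably controlled. The constant depends on the bisectional curvature of $\omega$. Indeed, if $\lambda_i$ are the eigenvalues of $\omega'$, the maximum principle has to absorb the term
\[
\sum_{i<j}R_{i\bar ij\bar j}\frac{(\lambda_i-\lambda_j)^2}{\lambda_i\lambda_j}.
\]
The same orthogonal bisectional curvatures govern the evolution of the Ricci tensor under the K\"ahler-Ricci flow. Chen and Li \cite{CL} dealt with them by assuming that the traceless bisectional curvature operator is $2$-nonnegative. They showed that the flow preserves this condition, that it gives these curvatures a sign, and that it lets the scalar curvature bound the whole curvature tensor. However, very few manifolds satisfy such a sign condition \cite{GZ}, and the curvature is unbounded whenever K\"ahler-Einstein manifolds degenerate to a singular space. One would like to know whether the second order estimate holds with no assumption at all on the bisectional curvature.

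For noncollapsed polarized manifolds with bounded Ricci curvature, the theory at the level of potentials is well developed. Donaldson and Sun \cite{DS1,DS2} showed that their Gromov-Hausdorff limits are normal complex spaces; see also Liu and Sz\'ekelyhidi \cite{LS1,LS2}. In the K\"ahler-Einstein setting of \cite{DS2}, the tangent cone at a point is unique and depends only on the singularity \cite{LX,LWX}. Much less is known about the metric itself. When the singularity is isomorphic to its tangent cone, Hein and Sun \cite{HS} and Chiu and Sz\'ekelyhidi \cite{CS} proved polynomial convergence to the cone. This holds for the metric if the link is smooth, and for the potential if it is not. The paper \cite{CS} also treats certain singularities which differ from their tangent cones. These arguments need a model metric. In general there is no model, the link is singular, and the convergence need not be polynomial \cite{Zh}. To our knowledge it has been open whether two singular K\"ahler-Einstein metrics on the same germ are even comparable.

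We answer both questions. Let $n\ge2$. Denote by $\cK(n,\kappa)$ the class of compact K\"ahler manifolds $(X^n,\omega)$ such that $\omega$ is the curvature form of a Hermitian holomorphic line bundle $\mathcal L$, and
\[
-\omega\le\Ric(\omega)\le\omega,\qquad \vol B(x,1)\ge\kappa\quad\text{for all }x\in X.
\]
The diameter is not restricted. A \emph{limit space} is a pointed Gromov-Hausdorff limit of members of some $\cK(n,\kappa)$. Our main result is:

\begin{theo}\label{main}
There is $r_0=r_0(n,\kappa)>0$ for which the following hold.
\begin{enumerate}
\item Let $(X,\omega),(X',\omega')\in\cK(n,\kappa)$. Let $\Phi:U\to U'$ be a biholomorphism between open subsets of $X$ and $X'$, with
\[
B(x,\rho)\subset U\subset B(x,r_0),\qquad B(\Phi(x),\rho)\subset U'\subset B(\Phi(x),r_0).
\]
Then $C^{-1}\omega\le\Phi^*\omega'\le C\omega$ at $x$, where $C=C(n,\kappa,\rho)$.
\item Let $(Z,\omega)$ and $(Z',\omega')$ be limit spaces, and let $\Phi:(Z,x)\to(Z',x')$ be any isomorphism of complex analytic germs. Then for some $C$ we have $C^{-1}\omega\le\Phi^*\omega'\le C\omega$ on the regular part of a neighborhood of $x$.
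\end{enumerate}
\end{theo}

In the second part, $Z$ and $Z'$ may come from different smoothings, and nothing is assumed about the singularity or its tangent cones. So for noncollapsed polarized K\"ahler-Einstein limits, the bi-Lipschitz type of the metric is an analytic invariant of the singularity. The proof rests on the following linear estimate.

\begin{theo}\label{linear}
Let $(M^n,\omega)$ be a K\"ahler manifold which is compact or Stein. Assume that $\omega$ is the curvature form of a Hermitian holomorphic line bundle and that $-\omega\le\Ric\le\omega$. If $B(x,1)$ is relatively compact and has volume at least $\kappa$, then every smooth real function $F$ satisfies
\[
|\partial\bar\partial F|(x)\le C(n,\kappa)\sup_{B(x,1)}\big(|F|+|\Delta F|+|\nabla\Delta F|\big).
\]
\end{theo}

\begin{rem}
The polarization cannot be dropped from Theorem \ref{main}. To see this, take two Ricci-flat metrics on a K3 surface, close to the same orbifold metric, in which a $(-2)$-curve has area $\e$ and $\e^2$. The upper Ricci bound cannot be dropped either, as smoothings of a conical metric show. We do not treat singular K\"ahler-Einstein spaces which are not limit spaces.
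\end{rem}

\begin{cor}\label{cor}
\begin{enumerate}
\item If $(X,\omega)$ and $(X,\omega')$ belong to $\cK(n,\kappa)$ and $\omega'=\omega+\ddb u$, then $C^{-1}\omega\le\omega'\le C\omega$ with $C=C(n,\kappa,\sup|u|)$.
\item If a germ $(Z,x)$ of a limit space is isomorphic to the germ of one of its tangent cones at the vertex, then near $x$ the metric is uniformly equivalent to the cone metric. The link may be singular.
\end{enumerate}
\end{cor}

The difficulty in Theorem \ref{linear} is that the deviations from a cone at successive scales are, a priori, only square summable. In Section 4 we prove a rate of convergence for the volume ratio near an arbitrary singular cone. This takes the place of the \L ojasiewicz inequality of Colding and Minicozzi \cite{CM}, which needs a smooth link. In Section 5 we derive a monotonicity formula from H\"ormander's estimate, and show that its error terms are summable. The formula is a quantitative version of the fact that subquadratic harmonic functions on Calabi-Yau cones are pluriharmonic \cite{CH,HS,Chiu}. In Section 6 we deform a given metric towards a K\"ahler-Einstein metric of Cheng-Yau type on a small domain, and integrate Theorem \ref{linear} along the deformation.

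\section{Basic K\"ahler geometry}

\subsection{Setup of notations}

We write $\omega=\sqrt{-1}g_{a\bar b}dz^a\wedge d\bar z^b$, and for real $F,G$ we put
\[
\Delta F=g^{a\bar b}F_{a\bar b},\quad \langle\nabla F,\nabla G\rangle=\operatorname{Re}g^{a\bar b}F_aG_{\bar b},\quad dd^c=\tfrac1{2\pi}\ddb,\quad dV=(\omega/2\pi)^n .
\]
Distances are normalized so that $\ddb|z|^2$ is the Euclidean metric. There $\Delta|z|^2=n$, $|\nabla|z|^2|^2=|z|^2$, and the unit ball has volume $1$. A \emph{potential} is a function $\vp$ with $\ddb\vp=\omega$. The $(2,0)$ part of the Hessian is written $\nabla\nabla F$. We abbreviate plurisubharmonic to psh.

We use freely the standard consequences of a Ricci bound and noncollapsing: volume comparison, the Sobolev and mean value inequalities, Green's function bounds, the gradient estimate for functions with bounded Laplacian, and the cutoff functions of \cite{CC}. Unless stated otherwise, $c$ and $C$ depend only on $n$ and $\kappa$.

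Until Section 6, $(M,\omega,x)$ is as in Theorem \ref{linear}, $\mathcal L$ is its line bundle, and $r$ is the distance from $x$. To work \emph{at scale $k$} is to replace $\omega$ by $4^k\omega$. Then $B_t$ is the ball of radius $t$ about $x$ in the new metric. Potentials, and the other real functions whose Hessians we estimate, are multiplied by $4^k$ as well.

Let $\theta(t)=t^{-2n}\vol B(x,t)$. We fix $C_n$ so that $\theta(t)-C_nt$ is decreasing and the numbers $\theta_k=\theta(2^{-k})-C_n2^{-k}$ satisfy $\theta_{k+1}-\theta_k\ge2^{-k}$. Set
\[
\e_k^2=\sum_{j\ge0}(1+|j-k|)^{-10}(\theta_{j+1}-\theta_j).
\]
Then
\begin{equation}\label{eps}
\sum_k\e_k^2\le C,\qquad \e_j\le(1+|j-k|)^5\e_k,\qquad \e_k^2\ge\max\{2^{-k},(1+k)^{-10}\}.
\end{equation}
If $\e_k\to0$ along a sequence of manifolds and scales, then by \cite{CC} a subsequence of the rescaled manifolds converges to a metric cone. We call it a \emph{limit cone}.

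\subsection{Results from Donaldson-Sun theory}

We quote three groups of results.

\medskip\noindent{\bf (F1)} (\cite{DS1}, \cite[Section 3]{LS1}.) If $\e_k$ is small, then for some $m\le C$ the bundle $\mathcal L^{m4^k}$ has a holomorphic section $s$ with $\big|\log|s|^2+mr^2\big|\le1/10$ on $B_{3/\sqrt m}$ at scale $k$.

\medskip\noindent{\bf (F2)} (\cite[Section 2 and Appendix]{DS2}, \cite{LS2}, \cite{LX}; see the survey \cite{Sun}.) A limit cone $\cC$ is Ricci-flat K\"ahler outside a closed set of real codimension at least four, and the convergence is $C^{1,\alpha}$ there. It is a normal affine variety. Its coordinate ring is $R=\bigoplus_{d\ge0}R_d$, where $R_d$ is the finite dimensional space of holomorphic functions homogeneous of degree $d$. Holomorphic functions on the regular part of a ball about the vertex expand in homogeneous series. The degrees which occur are algebraic numbers.

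Embed $\cC$ in $\CC^N$ by homogeneous generators $z_i$ of degrees $d_i>0$, and put $\mathbf d=(d_i)$. Let $w$ be a positive weight vector for which the ideal of $\cC$ is also homogeneous. Let $\Vol(w)$ be the integral of $d^c\Psi\wedge(dd^c\Psi)^{n-1}$ over the link, where $\Psi$ is any smooth real function on $\CC^N\setminus0$ with $\sum w_iz_i\partial_i\Psi=1$. Let $mA(w)$ be the $w$-weight of a nonzero parallel section of $K_\cC^m$, which exists for some $m$ by Lemma \ref{basic}(3). Then $\Vol(\mathbf d)$ is the volume of the unit ball of $\cC$, and the volume minimization principle holds:
\begin{equation}\label{volmin}
A(w)^n\Vol(w)\ge n^n\Vol(\mathbf d).
\end{equation}

\noindent{\bf (F3)} (\cite{DS1}, \cite[Section 2]{DS2}, \cite{LS1}.) There is $r_0(n,\kappa)>0$ with the following property. For $X\in\cK(n,\kappa)$, $x\in X$ and $\rho>0$ there are sections $s_0,\dots,s_N\in H^0(X,\mathcal L^k)$ such that
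\begin{itemize}
\item $k$, $N$, $\sup_X(|s_i|+|\nabla s_i|)$ and $\sup_{B(x,r_0)}|s_0|^{-1}$ are at most $C(n,\kappa,\rho)$;
\item $z=(s_i/s_0)_{i\ge1}$ vanishes at $x$, and $|z|\ge1$ on $B(x,r_0)\setminus B(x,\rho)$.
\end{itemize}
A limit space is a normal complex space, and its metric singular set lies locally in a proper analytic subset. Every germ of a holomorphic function on it is a uniform limit of holomorphic functions on the approximating manifolds.

\medskip
Some of the sources state these results for compact manifolds, for Einstein metrics, or for tangent cones. Compactness enters their proofs only through H\"ormander's estimate, which also holds on Stein manifolds. The Einstein condition is replaced by a Ricci bound in \cite{DS1,LS1,LS2}. All that is used about a tangent cone is that it is a metric cone and a noncollapsed limit with Ricci curvature tending to zero.

\begin{lem}\label{basic}
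There is $A_0=A_0(n,\kappa)$ such that the following hold.
\begin{enumerate}
\item For each $\tau\le A_0^{-2}$ there are $t\in[\tau,A_0\tau]$ and a potential $\vp$ on $B(x,3t)$ with $|\vp-r^2|\le t^2/10$. In particular $\{\vp<4t^2\}$ is a Stein open set containing $B(x,t)$.
\item On a limit cone, every element of $R$ is a locally uniform limit of holomorphic functions on the approximating manifolds.
\item For some $m\le A_0$ there is a holomorphic section $\Omega$ of $K_M^m$ on $B(x,A_0^{-1})$ with $\big|\log|\Omega|\big|+|\nabla\Omega|\le A_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eps}, every sufficiently long interval of scales contains one to which (F1) applies. Take $\vp=-m^{-1}\log|s|^2$.

(2) We argue as in \cite{DS2}. Multiply the function by a cutoff which vanishes near the singular set and has small Dirichlet energy, and transplant it to the manifolds. Then correct it by H\"ormander's estimate on a large Stein set from (1), with the bounded potential as weight.

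(3) Since $\e_k$ is small at some bounded scale, it suffices to treat a sequence converging to a cone. The canonical bundle of the cone is flat. By Dirichlet's approximation theorem applied to its holonomy, some power $K^m$ has a unit section with arbitrarily small covariant derivative on the support of the cutoff. The construction in (2) gives holomorphic sections whose norms are close to $1$ in $L^2(B_2)$. The curvature of $K^m$ tends to zero along the sequence, so Moser iteration eventually bounds their gradients on $B_{3/2}$ independently of $m$. Hence their norms are uniformly close to $1$ on $B_1$.
\end{proof}

From now on $k\ge k_0(n,\kappa)$, where $k_0$ is so large that $\Omega$ and a fixed bounded potential $\vp_*$ are defined on $B_{16}$ at scale $k_0$. Note that $\ddb\log|\Omega|^2=m\Ric$. At scale $k$ we normalize $|\Omega|(x)=1$, and then $\nabla\Omega=O(\e_k^2)$.

\section{Potentials on almost conical balls}

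We work at scale $k$. Let $f_k$ solve $\Delta f_k=n$ on $B_8$ with $f_k-r^2\in W^{1,2}_0(B_8)$. The first lemma is a version of estimates in \cite{CC,CJN}. It is important that the errors are quadratic in $\e_k$.

\begin{lem}\label{poisson}
Put $f=f_k$ and $Q=|\nabla f|^2-f$. On $B_4$ we have $|\nabla f|\le C$, $Q\le C\e_k^2$, and
\[
\|f-r^2\|_{W^{1,1}}+\int\big(|Q|+|\nabla\nabla f|^2+|\ddb f-\omega|^2\big)dV\le C\e_k^2 .
\]
Also $\|f_k-f_{k+1}\|_{C^1(B_3)}\le C\e_k^2$. If $h$ is harmonic and $t\le1$, then
\begin{equation}\label{mv}
\Big|\int_{B_t}(h-h(x))\,dV\Big|\le C\e_k^2\sup_{B_t}|\nabla h| .
\end{equation}
\end{lem}

\begin{proof}
The measure $n+C4^{-k}-\Delta r^2$ is nonnegative on $B_9$. Its integral against $(81-r^2)_+$ is $\int_{B_9}(81n-(n+1)r^2)dV+O(4^{-k})$. The last integral vanishes when $\theta$ is constant, and so it is $O(\e_k^2)$. Thus
\begin{equation}\label{mass}
\int_{B_8}|n-\Delta r^2|\le C\e_k^2 .
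\end{equation}
Stampacchia's estimate for the Dirichlet problem with measure data, which uses only the Sobolev inequality, gives $\|f-r^2\|_{W^{1,1}(B_8)}\le C\e_k^2$. The gradient estimate then bounds $|\nabla f|$ on $B_7$, so $\int_{B_7}|Q|\le C\e_k^2$. It also gives the bound for the harmonic function $f_k-f_{k+1}$. By the Bochner formula,
\[
\Delta Q=|\nabla\nabla f|^2+|\ddb f-\omega|^2+O(4^{-k}).
\]
The mean value inequality bounds $Q$ from above, and integration against a cutoff bounds the two Hessian terms.

For \eqref{mv}, assume $h(x)=0$. Green's formula with the function $r^{2-2n}-t^{2-2n}+(n-1)t^{-2n}(r^2-t^2)$ gives
\[
n\int_{B_t}h=-\int_{B_t}h\,\big((t/r)^{2n}-1\big)(n-\Delta r^2).
\]
By \eqref{mass} at the scales $k+i$, the right side is bounded by $C\sum_{i\ge0}2^{-i}\e_{k+i}^2\sup|\nabla h|$. Now use \eqref{eps}.
\end{proof}

For a real function $F$ define, at scale $k$,
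\[
D_k(F)=\inf\big\{\sup\nolimits_{B_2}|F-p| : p\text{ pluriharmonic on }B_2\big\}.
\]
Clearly $D_{k+1}(F)\le4D_k(F)$.

\begin{lem}\label{contract}
There is $\delta_0>0$ such that if $\e_k\le\delta_0$, then
\[
D_{k+1}(F)\le\tfrac12D_k(F)+C\big(\|\partial\bar\partial F\|_{L^2(B_2)}+\sup\nolimits_{B_2}|\Delta F|\big).
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence converging to a cone, with $|F|\le2$ on $B_2$ and $D_{k+1}(F)\ge1/2$, along which the last two terms tend to zero. A subsequence of the functions converges to a locally Lipschitz function $p$, pluriharmonic on the regular part of $B_2$. Dilation makes any loop in the regular part arbitrarily short, so the closed form $d^cp$ has no periods. Hence $p$ is the real part of a holomorphic function. By (F2) and Lemma \ref{basic}(2), it is a uniform limit on $B_{3/2}$ of pluriharmonic functions on the manifolds. So $D_{k+1}(F)\to0$, a contradiction.
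\end{proof}

Set $\beta_k=D_k(f_k-\vp_*)$ and $\sigma_k=\beta_k+\e_k^2$. Lemma \ref{basic}(1) gives $\beta_k\le C$. With the two preceding lemmas this yields $\beta_{k+1}\le\beta_k/2+C\e_k$ for every $k$. By \eqref{eps},
\begin{equation}\label{sigma}
\sigma_k\le C\e_k .
\end{equation}
We also have $\sigma_{k+1}\le C\sigma_k$.

Suppose $\e_k\le\delta_0$. Choose a potential within $2\sigma_k$ of $f_k$ on $B_2$, and add $C\sigma_k$ to it. Its difference from $f_k$ is harmonic, so we obtain a positive potential $\vp_k$ with
\begin{equation}\label{phi}
\|\vp_k-f_k\|_{C^1}\le C\sigma_k,\qquad |\nabla\vp_k|^2\le\vp_k\qquad\text{on }B_{3/2}.
\end{equation}
Thus $\log\vp_k$ is psh. Interpolating between the $L^1$ and Lipschitz bounds gives $|\vp_k-r^2|\le C\e_k^{1/(n+1)}$. After decreasing $\delta_0$, the Stein set $U_k=\{\vp_k<1\}\cap B_{3/2}$ lies between $B_{0.9}$ and $B_{1.1}$. Lemma \ref{poisson} and the Bochner formula for $\vp_k-f_k$ give
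\begin{equation}\label{l2}
\|\nabla\nabla\vp_k\|_{L^2(B_{5/4})}+\big\|\vp_k-|\nabla\vp_k|^2\big\|_{L^2(B_{5/4})}\le C\e_k .
\end{equation}
Finally, if $\Xi$ is Lipschitz and vanishes on $[1,\infty)$, then comparing $\vp_k$ with $r^2$ in $L^1$ gives
\begin{equation}\label{dh}
\int_{U_k}\Xi(\vp_k)\,dV=\theta_k\int_0^1\Xi(t)\,d(t^n)+O(\e_k\operatorname{Lip}\Xi).
\end{equation}

\section{The volume ratio along a neck}

Fix a small $\delta\le\delta_0^2$. A \emph{neck} is an interval of scales $[k_-,k_+]$ on which $\sum\e_k^2\le\delta$.

\begin{prop}\label{rate}
If $\delta=\delta(n,\kappa)$ is small enough, then for every neck and every $L\ge1$,
\[
\sum_{k_-+L\le k\le k_+-L}\e_k^2\le CL^{-2/3}.
\]
\end{prop}

By a dyadic decomposition and the definition of $\e_k$, it is enough to prove that on necks with $k_+=k_-+7L$ we have
\begin{equation}\label{goal}
\theta_{k_-+4L}-\theta_{k_-+3L}\le CL^{-2/3}.
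\end{equation}
Suppose that no $\delta$ and $C$ work. Then there is a sequence of such necks with $\delta\to0$, along which $L^{2/3}$ times the left side tends to infinity. In particular $L\to\infty$.

In the rest of this section we suppress the index of the sequence and pass to subsequences freely. Constants may depend on the sequence, but not on its member. We may assume that $\theta_k\to\theta_\infty$ uniformly on the necks. Every sequence of scales in the necks has a limit cone.

\subsection{Holomorphic functions}

This subsection adapts the three circles technique of \cite[Section 3]{DS2}. Let $\|h\|_k$ be the $L^2(B_1)$ norm at scale $k$; here $h$ itself is not rescaled.

Consider the restriction of holomorphic functions from scale $k$ to scale $k+1$. By Lemma \ref{basic}(2) and the min-max principle, its singular values converge to the numbers $2^{-d}$, where $d$ runs through the degrees of the limit cone with multiplicity. Consecutive scales have the same limit cone. So if the $i$-th singular value had different limits at two scales of the necks, every intermediate value would be a limit too. This is impossible, since the degrees are algebraic. We may therefore assume that all our limit cones have the same degrees and multiplicities. For real $d$, let $d^+$ be the least degree greater than $d$. Only finitely many degrees will be used.

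If $e$ is not a degree, then eventually, for all $k$ in the neck and all holomorphic $h$,
\begin{equation}\label{three}
\|h\|_{k+1}\ge2^{-e}\|h\|_k\quad\Longrightarrow\quad\|h\|_{k+2}\ge2^{-e}\|h\|_{k+1}.
\end{equation}
Indeed, a limit of counterexamples, normalized at scale $k+1$, would have homogeneous parts of norms $a_d$ with $\sum a_d^2=1$ and $\sum(4^{d-e}+4^{e-d})a_d^2\le2$.

Choose nested spaces $\cP_{\le d}$ of holomorphic functions on $B_2$ at scale $k_-$ which converge to $R_{\le d}$. By \eqref{three}, throughout the neck,
\begin{equation}\label{slow}
\|h\|_{k+1}\ge2^{-d-o(1)}\|h\|_k\qquad\text{for }h\in\cP_{\le d}.
\end{equation}
This growth bound and a dimension count show that $\cP_{\le d}$ converges to $R_{\le d}$ along every sequence of scales. Passing to the limit once more, we get
\begin{equation}\label{fast}
\|h\|_{k+1}\le2^{-d^++o(1)}\|h\|_k\qquad\text{if $h$ is holomorphic and orthogonal to $\cP_{\le d}$ at scale $k$}.
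\end{equation}
By \eqref{three}, the same inequality then holds at all earlier scales of the neck at which $h$ is defined. Let $\cP_d$ be the orthogonal complement of $\cP_{<d}$ in $\cP_{\le d}$ at scale $k_+$. Its elements satisfy $\|h\|_{k+1}=2^{-d+o(1)}\|h\|_k$ throughout the neck.

Now fix a sequence of scales $l\in[k_-+L,k_+-L]$ with limit cone $\cC$, and work at scale $l$. There $\cP_d$ converges to $R_d$. Choose $D$ such that $R_{\le D}$ generates $R$. Put
\[
\vp=\vp_l,\qquad U=U_l,\qquad \hat\e=\e_l+L^{-1}.
\]

\begin{lem}\label{poly}
Let $z_1,\dots,z_N$ be the union of orthonormal bases of the spaces $\cP_d$, $0<d\le D$, and give $z_i$ its degree $d_i$. Fix a real number $e$. Suppose that $h$ is holomorphic, $\|h\|_l\le C$, and $\|h\|_k\le2^{-(k-l)e+o(L)}$ for $k=k_-+1$ and for $k=k_+$. Then
\[
h=P(z)+O(2^{-cL})\quad\text{on }B_2,
\]
where $P$ is weighted homogeneous of degree $e$, with coefficients $O(\|h\|_l+2^{-cL})$.
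\end{lem}

\begin{proof}
Write $h=h_-+h_0+h_+$ orthogonally at scale $k_+$, with $h_-\in\cP_{<e}$, $h_0\in\cP_e$ and $h_+\perp\cP_{\le e}$. By \eqref{slow} we have $\|h_-\|_{l-2}\le2^{-cL}$. Also by \eqref{slow}, $h_-+h_0$ obeys the assumed bound at scale $k_-+1$. Hence so does $h_+$, and \eqref{fast} gives $\|h_+\|_{l-2}\le2^{-cL}$. Thus $h=h_0+O(2^{-cL})$ on $B_2$.

This applies in particular to the monomials in $z$ of degree $e$. Their limits span $R_e$, so their $\cP_e$ components span $\cP_e$ with uniformly bounded coefficients. The lemma follows.
\end{proof}

\subsection{A mass which is stable under perturbation}

Let $z=(z_1,\dots,z_N)$ be any holomorphic maps converging to a system of homogeneous generators of $R$, of degrees $d_i>0$. For each set $I$ of $n+1$ indices, fix a nonzero weighted homogeneous polynomial $P_I$ in the variables $z_i$, $i\in I$, which vanishes on $\cC$. Let $e_I$ be its degree. For $w$ near $\mathbf d$ put
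\[
\Psi_w=\widetilde{\max}_i\big(w_i^{-1}\log|z_i|^2+c_i\big).
\]
Here $\widetilde\max$ is a regularized maximum. It is smooth, convex and increasing, it commutes with adding a constant, and it depends only on the arguments within $2$ of the largest. So $\Psi_w$ is smooth and psh on $\CC^N\setminus0$, and $\sum w_iz_i\partial_i\Psi_w=1$.

Choose the constants $c_i$ so that the numbers $\sum_i\alpha_id_ic_i$ are very far apart for distinct monomials $z^\alpha$ of each $P_I$. If for $w=\mathbf d$ the arguments indexed by $I$ are all within $3$ of the largest, then one monomial of $P_I$ dominates the others. In that case $|P_I|\ge c_0\exp(e_I\Psi_{\mathbf d}/2)$, for a fixed $c_0>0$. On the other hand, where $\widetilde\max$ depends on at most $n$ arguments, its Hessian has rank at most $n-1$. Therefore, as a form on $\CC^N$,
\begin{equation}\label{maximal}
(dd^c\Psi_{\mathbf d})^n=0\quad\text{wherever }|P_I|<c_0\exp(e_I\Psi_{\mathbf d}/2)\text{ for all }I.
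\end{equation}

For the same reason, the forms $\gamma_w=d^c\Psi_w\wedge(dd^c\Psi_w)^{n-1}$, with $w$ near $\mathbf d$, are closed on a fixed neighborhood $W$ of $\cC\cap\{1/4\le r^2\le1/2\}$ in $\CC^N$. We take $W$ with finitely generated homology. The images under $z$ of the regular level sets $\{\vp=t\}$, $1/4\le t\le1/2$, are homologous integral cycles in $W$. Their periods converge to those of the link of $\cC$. To see this, write the period of a closed form $\gamma$ as $\int z^*(d\chi\wedge\gamma)$ for a fixed cutoff $\chi$ on $\CC^N$, and use $|\nabla z|\le C$ and volume convergence. Since their real homology classes lie in a lattice, they are eventually constant. We conclude that eventually
\begin{equation}\label{period}
\int_{\{\vp=t\}}z^*\gamma_w=\mathcal V(w),\qquad\text{where }\ \mathcal V(w)=\int_{\text{link of }\cC}\gamma_w .
\end{equation}
The function $\mathcal V$ is smooth. It equals $\Vol$ where the latter is defined, and $\mathcal V(\mathbf d)=\theta_\infty$.

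\subsection{The lower bound}

\begin{lem}\label{lower}
$\theta_l\ge\theta_\infty-C\hat\e$.
\end{lem}

\begin{proof}
We divide the proof into three steps.

(1) \emph{Approximate eigenfunctions.} For $0\ne h\in\cP=\cP_{\le D}$ and $k\ge k_-+3$, put $E_kh=g^{a\bar b}h_a(f_k)_{\bar b}$. Lemma \ref{poisson} gives $\|\bar\partial E_kh\|_{L^2(U_{k-1})}\le C\e_k\|h\|_k$. By H\"ormander's estimate, $E_kh$ is within $C\e_k\|h\|_k$ of a holomorphic function. Also $\|E_{k+1}h-E_kh\|_{k+1}\le C\e_k^2\|h\|_k$.

Let $x_k$ be the distance from $E_kh$ to $\cP$ in the norm $\|\cdot\|_k$, divided by $\|h\|_k$. It is bounded, and \eqref{slow} and \eqref{fast} give $x_{k+1}\le2^{-c}x_k+C\e_k$. Hence $x_l\le C\hat\e$.

Let $V=\nabla^{1,0}\vp$. For holomorphic $h,h'$, integration by parts gives
\[
\int_{\{\vp<1/2\}}(Vh)\overline{h'}\,dV=\int(\tfrac12-\vp)_+\,g^{a\bar b}h_a\overline{h'_b}\,dV .
\]
So $V$ is symmetric on holomorphic functions in $L^2(\{\vp<1/2\})$. Take an orthonormal eigenbasis of its compression to $\cP$, and discard the element which tends to a constant. The remaining elements $z_i$ converge to homogeneous generators of $R$. By \eqref{phi} and the bound on $x_l$,
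\begin{equation}\label{eigen}
Vz_i=w_iz_i+O(\hat\e)\ \text{ in }L^2(B_1),\qquad w_i\to d_i .
\end{equation}
The symmetry of $V$ has the following consequence.
\begin{itemize}
\item[$(*)$] Suppose that two bounded holomorphic functions are eigenfunctions of $V$ up to $O(\hat\e)$, with real eigenvalues, and that their limits are not orthogonal. Then the eigenvalues differ by $O(\hat\e)$.
\end{itemize}

(2) \emph{We show $\mathcal V(w)\ge\theta_\infty-C\hat\e$.} Let $\mathfrak t$ be the space of $w'\in\mathbb R^N$ such that $\langle\alpha-\alpha',w'\rangle=0$ whenever the monomials $z^\alpha$ and $z^{\alpha'}$ are not orthogonal on $\cC\cap\{r^2<1/2\}$. The ideal of $\cC$ is homogeneous for every $w'\in\mathfrak t$. Finitely many of these equations define $\mathfrak t$. So by $(*)$ there is $w'\in\mathfrak t$ with $|w-w'|\le C\hat\e$.

Choose a set $I$ of $n$ indices such that the holomorphic function $J=(dz_I)^m/\Omega$ has a nonzero limit. By \eqref{l2} and \eqref{eigen}, both $G=Vz_i-w_iz_i$ and $\bar\partial G$ are $O(\hat\e)$ in $L^2(B_1)$. The K\"ahler identities then give $\partial G=O(\hat\e)$ in $L^2(\{\vp<1/2\})$. Since $\nabla_aV^b=\delta_a^b$, we get
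\[
\nabla_V\,dz_i=\partial(Vz_i)-dz_i=(w_i-1)dz_i+O(\hat\e).
\]
So $J$ is an approximate eigenfunction with eigenvalue $m(\sum_Iw_i-n)$. Its limit has $w'$-weight $m(\sum_Iw_i'-A(w'))$, and is not orthogonal to some monomial of that weight. Now $(*)$ gives $A(w')=n+O(\hat\e)$. The claim follows from \eqref{volmin} and the smoothness of $\mathcal V$.

(3) \emph{We show $\theta_l=\mathcal V(w)+O(\hat\e)$.} Put $u=\log\vp$ and $\Psi=\Psi_w\circ z$. The integral of $d^cu\wedge(dd^cu)^{n-1}$ over $\{\vp=t\}$ is $t^{-n}\vol\{\vp<t\}$. By \eqref{dh}, its average over $t\in[1/4,1/2]$ is $\theta_l+O(\hat\e)$. In view of \eqref{period} and Stokes' theorem, it suffices to show that the top degree forms
\[
\Theta=\partial(u-\Psi)\wedge\bar\partial u\wedge(\partial\bar\partial u)^j\wedge(\partial\bar\partial\Psi)^{n-1-j}
\]
are $O(\hat\e)$ in $L^1(\{1/4<\vp<1/2\})$.

All the factors are bounded. Let $\eta=(\vp-|V|^2)+\sum_i|Vz_i-w_iz_i|$, which is $O(\hat\e)$ in $L^2$. We have
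\[
V(u-\Psi)=O(\eta),\qquad \iota_V\partial\bar\partial u=\vp^{-2}(\vp-|V|^2)\bar\partial\vp,\qquad \iota_V\partial\bar\partial\Psi=O(\eta).
\]
Hence $|V||\Theta|\le C\eta$. Since $|V|^2\ge1/8$ or $\eta\ge1/8$ at each point, $|\Theta|\le C\eta$.
\end{proof}

\subsection{The upper bound}

The next proof combines the use of Bergman kernels in \cite{BL} with envelopes as in \cite{RW}. It is an analytic relative of Fujita's volume estimate \cite{Fu}. We use Berndtsson's theorem \cite{Be} in the following form. Let $U$ be Stein, let $\mu$ be a Ricci-flat volume form on $U$, and let $v_{\operatorname{Re}t}(y)$ be psh in $(y,t)\in U\times\CC$. Then
\[
\mathcal B(t)=\log\sup\Big\{|h(x)|^2 : h\text{ holomorphic},\ \int_U|h|^2e^{-v_t}d\mu\le1\Big\}
\]
is convex. (On Stein manifolds this follows from the optimal extension theorem, as in \cite{GuZ}.) We write $\capa$ for the Bedford-Taylor capacity \cite{BT}.

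\begin{lem}\label{upper}
If $\e_l\le L^{-1/2}$, then $\theta_l\le\theta_\infty+(\log L)^C\hat\e$.
\end{lem}

\begin{proof}
Let $\La$ be a large fixed multiple of $\log L$. We write $\mathrm{err}$ for any quantity bounded by $\La^C\hat\e$. Put $\psi=\La\vp$ and $d\mu=|\Omega|^{2/m}dV=(1+O(\e_l^2))dV$. Let $\nu$ be the probability measure on $U$ proportional to $e^{-\psi}d\mu$. Take $z$ as in Lemma \ref{poly}, and set
\[
\Psi=\Psi_{\mathbf d}\circ z,\qquad T=c'L,\qquad S=\{\Psi\le-T\}\cap U,
\]
where $c'>0$ is small. Fix $C_1$ such that $\{\Psi\le1-C_1\}\cap U$ is compact in $\{\vp<1/4\}$. We divide the proof into four steps.

(1) \emph{The set $S$.} We claim that for all holomorphic $h$ on $U$,
\begin{equation}\label{S}
\capa(S,U)\le\theta_\infty(T-C_1)^{-n},\qquad |h(x)|^2\le Ce^{nT}\int_S|h|^2d\mu .
\end{equation}
Lemma \ref{poly} applies to $P_I(z)$, which tends to zero. It gives $|P_I(z)|\le o(1)\exp(e_I\Psi/2)+C2^{-cL}$. By \eqref{maximal}, $(dd^c\Psi)^n=0$ on $U\cap\{\Psi>-2T\}$. So $\max(\Psi,-T)$ is, up to an affine change, the extremal function of $S$ in $U\cap\{\Psi<-C_1\}$. Its mass is $\theta_\infty$ by \eqref{period}. This proves the first inequality.

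Put $\tilde z_i=e^{Td_i/2}z_i$. For a set $I$ of $n$ indices, apply Lemma \ref{poly} to $(dz_I)^m/\Omega$ with $e=m(\sum_Id_i-n)$. Its hypothesis follows from the gradient estimate. We get $|d\tilde z_I|^2\le Ce^{nT}$ on $S$, so $(dd^c|\tilde z|^2)^n\le Ce^{nT}d\mu$ there. The preimage in $U$ of a small fixed ball about $0$ under $\tilde z$ lies in $S$, and $\tilde z$ is proper, hence finite, on it. Moreover $\tilde z(x)\to0$, because $|z_i(x)|\le C\|z_i\|_{k_+}$. The second inequality is now Lelong's sub-mean value inequality for the psh function $|h|^2$ and the measure $(dd^c|\tilde z|^2)^n$.

(2) \emph{The reproducing kernel.} Let $h$ be holomorphic with $\|h\|_{L^2(\nu)}=1$. The mean value inequality on balls of radius $c/\La$ gives $|h|+|\nabla h|\le\La^Ce^{\psi/2}$ on $\{\vp\le2/3\}$. Let $\Xi(t)=(e^{-\La t}-e^{-\La/2})_+$. In $\int(h-h(x))e^{-\psi}d\mu$ we may replace $e^{-\psi}d\mu$ first by $\Xi(\vp)dV$ and then by $\Xi(r^2)dV$, at the cost of $\mathrm{err}$. Here we use $\sup|\vp-r^2|\le1/\La$ and $\|\vp-r^2\|_{L^1}\le C\e_l$. By \eqref{mv}, the resulting integral is $\mathrm{err}$. Thus $h(x)=\int h\,d\nu+\mathrm{err}$. In other words, the reproducing kernel $k_x$ at $x$ satisfies
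\begin{equation}\label{kernel}
\|k_x-1\|_{L^2(\nu)}=\mathrm{err}.
\end{equation}

(3) \emph{Envelopes.} For $\lambda\in L^{-1}\mathbb Z\cap[0,c\La]$, let $u_\lambda$ be the regularized supremum of the psh functions on $U$ lying below $\psi-\lambda T1_S$. Then $-\lambda T\le u_\lambda\le\psi\le\La$. Choose a smooth $\chi\le0$ with $\chi(t)=t$ for $t\le-C_1$ and $\chi(t)=0$ for $t\ge1-C_1$. We have $\ddb\chi(\Psi)\ge-C\omega$. So $\psi+\lambda\chi(\Psi)$ is a competitor if $c$ is small, and $u_\lambda=\psi$ near $\partial U$.

Hence $u_\lambda$ and $\psi$ have the same total Monge-Amp\`ere mass. Also $(dd^cu_\lambda)^n\le(dd^c\psi)^n$ on $\{u_\lambda=\psi\}$, and $(dd^cu_\lambda)^n=0$ on $\{u_\lambda<\psi\}\setminus S$. Therefore
\[
\La^n\vol\{u_\lambda<\psi\}\le\int_S(dd^cu_\lambda)^n\le(\lambda T+\La)^n\capa(S,U)\le\theta_\infty\lambda^n+\mathrm{err}.
\]
Put $s=(\theta_\infty/\theta_l)^{1/n}\lambda$. Using $e^{-\psi}\le(e^{-\psi}-e^{-s})_++e^{-s}$ and \eqref{dh}, we get
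\[
\nu\{u_\lambda<\psi\}\le\frac1{n!}\int_0^se^{-t}\,d(t^n)+\mathrm{err}.
\]
Let $\lambda(y)$ be the largest $\lambda$ with $u_\lambda(y)=\psi(y)$. Summing over $\lambda$ gives
\begin{equation}\label{mean}
\int\lambda(y)\,d\nu\ge n(\theta_l/\theta_\infty)^{1/n}-\mathrm{err}.
\end{equation}

(4) \emph{Convexity.} Apply Berndtsson's theorem to $v_t=\max_\lambda(u_\lambda+\lambda t)$. We have $v_0=\psi$, and $v_T\le\La$ almost everywhere on $S$. Thus $\mathcal B(0)\ge-C$, and \eqref{S} gives $\mathcal B(T)\le nT+\La+C$. By convexity, $\mathcal B'(0+)\le n+\mathrm{err}$. On the other hand $v_t\ge\psi+t\lambda(\cdot)$, so testing with $k_x$ gives
\[
\mathcal B'(0+)\ge\int\lambda(y)|k_x|^2d\nu\Big/\int|k_x|^2d\nu .
\]
Together with \eqref{kernel} and \eqref{mean}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}]
Divide the neck into seven intervals of length $L$. Choose scales in the second and the sixth at which $\e_l\le L^{-1/2}$. By Lemmas \ref{lower} and \ref{upper}, $\theta_k$ increases by at most $(\log L)^CL^{-1/2}$ between them. So the middle halves of the third and fifth intervals contain scales at which $\e_l\le(\log L)^CL^{-3/4}$. Applying the two lemmas at these scales bounds the left side of \eqref{goal} by $(\log L)^CL^{-3/4}$. This contradicts the choice of the sequence.
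\end{proof}

\section{Proof of Theorem \ref{linear}}

Constants again depend only on $n$ and $\kappa$.

\subsection{A monotonicity formula}

Let $k$ lie in a neck and let $\La\ge2$. At scale $k$ write $\e=\e_k$, $\vp=\vp_k$ and $\psi=\La\vp$. In this subsection, norms and inner products refer to the measure $dm=e^{-\psi}dV$ on $U_k$, and $\Pi$ is the orthogonal projection onto the holomorphic functions. Since $\Ric+\ddb\psi\ge(\La-4^{-k})\omega$, H\"ormander's estimate says that the quadratic form
\[
\cQ(F)=(1+\e^2)\La^{-1}\int|\nabla F|^2dm-\|F-\Pi F\|^2
\]
is nonnegative on real functions.

For a real harmonic $v$, let $\tilde v$ be its component orthogonal to the pluriharmonic functions. Then $\Pi\tilde v=0$. Put
\begin{gather*}
\eta=\min\{1,e^{(\psi-\La/2)/8}\},\qquad\zeta=1-\eta,\qquad \xi=\e^2+e^{-\La/16},\\
Y_k(v,\La)^2=\La^{n+2}\|\tilde v\|^2,\qquad \cE(v)=\cQ(\zeta\tilde v)+\int\eta\tilde v^2dm\ \ge0 .
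\end{gather*}
Note that $\zeta$ is supported in $\{\vp\le1/2\}$ and that $\int\eta\,dm\le Ce^{-\La/16}$.

\begin{lem}\label{mono}
We have $\La\partial_\La Y_k^2\le-\La^{n+2}\cE+C\xi Y_k^2$. If $k+1$ also lies in the neck, then
\[
Y_{k+1}(v,\La)\le e^{C\La\sigma_k}Y_k(v,4\La).
\]
\end{lem}

\begin{proof}
The second statement follows from $U_{k+1}\subset U_k$ and $|\vp_{k+1}-\vp_k|\le C\sigma_k$. For the first, $\tilde v$ is a minimizer, so
\[
-\La\partial_\La Y_k^2=\La^{n+2}\int\tilde v^2(\psi-n-2)\,dm .
\]
We have $\Delta\tilde v=0$, $\Delta\psi=n\La$ and $|\nabla\psi|^2\le\La\psi$. Regard $\zeta$ as a function of $\psi$, with $\zeta'=-\eta/8$ on its support. Integration by parts gives
\[
\frac2\La\int|\nabla(\zeta\tilde v)|^2dm\le\int\tilde v^2\big[(\zeta^2-2\zeta\zeta'+2\zeta'^2)\psi-n\zeta^2\big]dm\le\int\tilde v^2\big[\psi-n-\eta(\tfrac\psi2-2n)\big]dm .
\]
Since $\Pi(\zeta\tilde v)=-\Pi(\eta\tilde v)$, we also have $\|\zeta\tilde v-\Pi(\zeta\tilde v)\|^2\ge\int\tilde v^2(1-2\eta)dm$. Combining the two,
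\[
\int\tilde v^2(\psi-n-2)dm\ge\cQ(\zeta\tilde v)+\int\tilde v^2\eta(\tfrac\psi2-2n-4)dm-2\e^2\|\tilde v\|^2 .
\]
Finally, $\eta(\psi/2-2n-4)\ge\eta-Ce^{-\La/16}$.
\end{proof}

The main error in Lemma \ref{mono} is $\sigma_k$. It comes from $b_k=f_k-\vp_k$, which is itself harmonic, so the lemma applies to it. The next estimate shows that $b_k$ decays unless it is already much smaller than $\e_k$.

\begin{lem}\label{dissip}
For $b=b_k$ we have $\|\tilde b\|^2\le C(\xi\,\cE(b))^{1/2}+C\La^n\e^2\|\tilde b\|$.
\end{lem}

\begin{proof}
Let $\cD=-\La^{-1}\Delta+\langle\nabla\vp,\nabla\,\cdot\,\rangle$. Then $\La^{-1}\int\langle\nabla F,\nabla G\rangle dm=\langle F,\cD G\rangle$ for compactly supported $F$. Take $G=\vp+2b-n/\La$. A direct computation gives
\[
\cD G=G-b+Q',\qquad Q'=Q-|\nabla b|^2,\qquad\int|Q'|\,dV\le C\e^2 .
\]
By \eqref{phi} and \eqref{l2}, $b=O(\e)$ uniformly and $G=\cD\vp+O(\e)$ in $L^2$.

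We first show that $\|\Pi G\|^2+\cQ(G)\le C\xi$. The function $\La^{-1}e^\psi g^{a\bar c}\partial_a(\zeta e^{-\psi}\vp_{\bar c})$ is orthogonal to the holomorphic functions, and it equals $-\cD\vp+O(\eta)$. This bounds $\|\Pi G\|$. Next, $\La^2e^{-\psi}\cD\vp=\Delta e^{-\psi}$ and $b$ is harmonic. Cutting off $e^{-\psi}$ in $\{1/2<\vp<3/4\}$ gives $\langle\cD\vp,b\rangle=O(\xi)$, and so $\langle G,b\rangle=O(\xi)$. Using $\zeta$ as a cutoff, we obtain
\[
\La^{-1}\int|\nabla G|^2dm=\langle G,\cD G\rangle+O(\xi)=\|G\|^2+O(\xi).
\]
This bounds $\cQ(G)$.

Now take $F=\zeta\tilde b$ and write $\cE=\cE(b)$. Both $\cQ(F)$ and $\|\Pi F\|^2$ are at most $\cE$. The bilinear form of $\cQ$ is
\[
\cQ(F,G)=-\langle F,b\rangle+\langle F,Q'\rangle+\operatorname{Re}\langle\Pi F,\Pi G\rangle+O(\e^2\|\tilde b\|).
\]
By the Cauchy-Schwarz inequality, the left side and the third term on the right are $O((\xi\cE)^{1/2})$. Also $\langle F,b\rangle=\|\tilde b\|^2+O(\e\cE^{1/2})$. The mean value inequality on balls of radius $c/\La$ gives $|F|\le C\La^ne^{\psi/2}\|\tilde b\|$. So $|\langle F,Q'\rangle|\le C\La^n\e^2\|\tilde b\|$, and the lemma follows.
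\end{proof}

\begin{prop}\label{sum}
On a neck put $\ell_k=2+\min\{k-k_-,k_+-k\}$. Then $\sum_k\sigma_k\log\ell_k\le C$.
\end{prop}

\begin{proof}
By a dyadic decomposition, it suffices to show $\sum_{k\in I}\beta_k\le CL^{-1/10}$ for an interval $I$ of large length $L$ at distance at least $3L$ from the ends. Let $P$ denote a power of $\log L$, which may change from line to line.

By Proposition \ref{rate}, $\sum\e_k^2\le CL^{-2/3}$ over the scales within $2L$ of $I$. Choose $k_1$ between $L$ and $2L$ steps before $I$ with $\e_{k_1}\le CL^{-5/6}$. For $k$ from $k_1$ to the end of $I$, and $s\in[k,k+1)$, put
\[
\La=32\cdot4^{s-k}\log L,\qquad Y(s)=Y_k(b_k,\La),\qquad W(s)=\La^{n+2}\cE(b_k)/Y(s),
\]
with $W=0$ where $Y=0$. Then $Y\le P\e_k$ and $\int\xi\,ds\le CL^{-2/3}$.

Lemma \ref{mono} gives $Y'\le-cW+C\xi Y$ between integers. Modulo pluriharmonic functions, $b_{k+1}-b_k=f_{k+1}-f_k=O(\e_k^2)$. So Lemma \ref{mono} and \eqref{sigma} show that $Y$ jumps up by at most $P\e_k^2$ at $s=k+1$. Hence $\int W\,ds\le PL^{-2/3}$. Lemma \ref{dissip} gives $Y\le P(\xi W)^{1/3}+P\e_k^2$. By H\"older's inequality,
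\[
\int Y\,ds\le P\big(L\cdot L^{-2/3}\cdot L^{-2/3}\big)^{1/3}+PL^{-2/3}\le PL^{-1/9}.
\]
Fix $i$ with $4^i$ comparable to $\log L$. The weight $e^{-\psi}$ is bounded below on $B_{2^{2-i}}$. So the mean value inequality gives $\beta_{k+i}\le PY(s)+P\e_k^2$ for $s\in[k,k+1)$. Summing over $k$ finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}

Let $v$ be harmonic. On a neck take $\La_k=32\log\ell_k$, so that $\La_k\le4\La_{k+1}$. Lemma \ref{mono} gives
\[
Y_{k+1}(v,\La_{k+1})\le\exp\big(C\sigma_k\log\ell_k+C\ell_k^{-2}\big)\,Y_k(v,\La_k).
\]
By Proposition \ref{sum}, the product of these factors is bounded. At both ends $\La_k=32\log2$, so the mean value inequality gives $D_{k_++2}(v)\le CD_{k_-}(v)$.

By \eqref{eps}, any interval of scales is the union of a bounded number of necks and single scales. Hence $D_j(v)\le CD_k(v)$ for all $j\ge k\ge k_0$. As $j\to\infty$ the rescaled metrics converge smoothly to the flat one, and we obtain
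\begin{equation}\label{harm}
|\partial\bar\partial v|(x)\le CD_k(v).
\end{equation}

For general $F$ we use the argument of X.-J. Wang \cite{Wa}, in the original metric. Normalize the supremum in the theorem to be $1$. Let $F_k$ solve $\Delta F_k=\Delta F(x)$ on $B(x,2^{-k})$ with boundary values $F$. Then $|F_k-F|\le C8^{-k}$. Applying \eqref{harm} to $F_{k+1}-F_k$ gives $|\partial\bar\partial(F_{k+1}-F_k)|(x)\le C2^{-k}$. Applying it to $F_{k_0}-n^{-1}\Delta F(x)\,\vp_*$ gives $|\partial\bar\partial F_{k_0}|(x)\le C$. By the Schauder estimate for the fixed smooth metric, $\partial\bar\partial F_k(x)\to\partial\bar\partial F(x)$. This proves Theorem \ref{linear}.\qed

\section{Proof of Theorem \ref{main}}

In this section $(X,\omega)\in\cK(n,\kappa)$, and $r_0$ is the constant in (F3). We first compare volume with capacity.

\begin{lem}\label{volcap}
Let $\vp$ and $t$ be given by Lemma \ref{basic}(1) at a point $y$. Let $D=\{\vp<t'\}$, where $t'$ is a regular value close to $4t^2$. Then $\vol S\le C(n,\kappa,t)\capa(S,D)^2$ for every compact $S\subset B(y,t/2)$.
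\end{lem}

\begin{proof}
Let $h\le0$ be psh with $\|h\|_{L^1(B(y,t))}=1$. Take any point of $B(y,t/2)$ as the base point $x$. Along a neck put $N_k=\int_{U_k}(1-\vp_k)\Delta h\,dV$, computed at scale $k$ without rescaling $h$. Since $\log\vp_k$ is psh, Lelong's monotonicity shows that $s^{-n}\int(s-\vp_k)_+\Delta h\,dV$ increases with $s\le1$. As $|\vp_{k+1}-\vp_k|\le C\sigma_k$, this gives $N_{k+1}\le(1+C\sigma_k)N_k$.

By Proposition \ref{sum} and the decomposition into necks, the functions
\[
h_k(x)=2^{k(2n-2)}\int_{B(x,2^{-k})}\Delta h\,dV\qquad(2^{-k}\le t/8)
\]
are uniformly bounded on $B(y,t/2)$. Their $L^1$ norms are $O(4^{-k})$, so their $L^{2n}$ norms are summable. Green's representation gives $-h\le C+C\sum h_k$. Thus, for every psh $h\le0$,
\[
\|h\|_{L^{2n}(B(y,t/2))}\le C\|h\|_{L^1(B(y,t))}.
\]
Apply this to the relative extremal function $h$ of $S$ in $D$. It equals $-1$ almost everywhere on $S$. It also satisfies $\int_D(-h)^n(dd^c\vp)^n\le C\capa(S,D)$, by $n$ integrations by parts \cite{Bl}. The lemma follows.
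\end{proof}

For a volume form $V$, we write $\ddb\log V$ for minus its Ricci form.

\begin{prop}\label{deform}
For each $\rho>0$ there is $\rho_1=\rho_1(n,\kappa,\rho)\in(0,\rho)$ with the following property. Let $H\ge0$ be a smooth psh function on $B(x,\rho)$ which vanishes on $B(x,2\rho_2)$, where $2\rho_2\le\rho_1$. Then for every $s\ge0$ there is a smooth volume form $V_s$ on $B(x,\rho_1)$, with $\ddb\log V_s>0$, such that
\begin{gather}
(\ddb\log V_s)^n=e^{-sH}V_s,\qquad V_s\ge C^{-1}e^{sH}\omega^n,\label{Veq}\\
C^{-1}\omega\le\ddb\log V_s\le C\omega\quad\text{on }B(x,\rho_2).\label{Vest}
\end{gather}
Here $C=C(n,\kappa,\rho,\rho_2)$ does not depend on $s$ or $H$.
\end{prop}

\begin{proof}
We divide the proof into four steps.

(1) \emph{Making the metric Einstein near $x$.} Take $\vp$ and a small $t\le\rho/3$ from Lemma \ref{basic}(1). The Ricci potential $m^{-1}\log|\Omega|^2$ has bounded complex Hessian. By Lemma \ref{contract} and \eqref{eps}, its norms $D_k$ are bounded. So $\Ric$ has a potential of size $Ct^2$ on $B(x,3t)$. Fix $a=a(n,\kappa)\ge2$ so large that on $B(x,3t)$
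\[
\alpha_0:=a\omega+\Ric=a\ddb p,\qquad|p-r^2|\le t^2/5 .
\]
Let $\chi$ be convex and increasing, constant on $(-\infty,2]$, and equal to the identity on $[3,\infty)$. The function $h=a(t^2\chi(p/t^2)-p)$ is supported in $B(x,2t)$, and $|h|\le Ct^2$, $|\nabla h|\le Ct$. The forms $\alpha_\tau=\alpha_0+\tau\ddb h$, $\tau\in[0,1]$, satisfy $0\le\alpha_\tau\le C\omega$ on $X$. Moreover $\alpha_1=0$ on $B(x,t)$.

By \cite{Au,Yau} we can solve
\[
\hat\omega_\tau^n=e^{av_\tau-\tau h}\omega^n,\qquad\hat\omega_\tau=\omega+\ddb v_\tau .
\]
Then $\Ric(\hat\omega_\tau)=-a\hat\omega_\tau+\alpha_\tau$. Differentiating gives $\Delta_{\hat\omega_\tau}\dot v=a\dot v-h$, so $|\dot v|\le Ct^2$. As long as $\omega/2\le\hat\omega_\tau\le2\omega$, the metric $\hat\omega_\tau$ is polarized and noncollapsed and has bounded Ricci curvature. The gradient estimate and Theorem \ref{linear}, applied to a fixed integer multiple of it, give $|\partial\bar\partial\dot v|\le Ct$ on $X$. So for small $t$ the inequality $\omega/2\le\hat\omega_\tau\le2\omega$ persists up to $\tau=1$. We fix such a $t$, bounded below by some $\rho_1(n,\kappa,\rho)$.

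(2) \emph{The deformation.} The local potential $P=at^2(\chi(p/t^2)-\chi(0))$ of $\alpha_1$ vanishes on $B(x,t)$ and is at least $ct^2$ outside $B(x,2t)$. For large $N$, a regularized maximum of $H$ and $NP-3$ equals $H$ on $B(x,t)$, and equals $NP-3$ near $\partial B(x,5t/2)$. Extend its $\ddb$ by $N\alpha_1$. We get a smooth closed form $\beta\ge0$ on $X$, equal to $\ddb H$ on $B(x,t)$. For $s\ge0$ solve
\[
\omega_s^n=e^{au_s-h}\omega^n,\qquad\omega_s=\omega+\tfrac sa\beta+\ddb u_s .
\]
Then $\omega_0=\hat\omega_1$, and
\[
\Ric(\omega_s)=-a\omega_s+\alpha_1+s\beta\ge-a\omega_s,\qquad(\Delta_s-a)\dot u_s=-a^{-1}\tr_{\omega_s}\beta\le0 .
\]
Thus $\dot u_s\ge0$ and $u_s\ge-C$. On $B(x,t)$ put $V_s=e^{sH}(a\omega_s)^n$. Then $\ddb\log V_s=a\omega_s$, and \eqref{Veq} holds.

The function $F=\log(V_s/\omega^n)$ satisfies $\Delta_\omega F\ge ne^{(F-sH)/n}-n$. Apply the maximum principle to $F+2n\log\chi_1$, where $\chi_1$ is a cutoff for $\omega$ supported in $B(x,2\rho_2)$. We get
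\begin{equation}\label{uup}
u_s\le C\quad\text{on }B(x,3\rho_2/2).
\end{equation}

(3) \emph{The geometry of $\omega_s$.} Let $y\in B(x,\rho_2)$ and $\rho_3\le\rho_2/4$. Take the sections of (F3) at $y$ for the radius $\rho_3$. The sections $\varsigma=s_0\nabla s_i-s_i\nabla s_0$ of $T^*X\otimes\mathcal L^{2k}$ are holomorphic. Measure them using $\omega_s$ and the given metric on $\mathcal L$. As in the Chern-Lu inequality, the Bochner formula gives
\[
\Delta_s\log|\varsigma|_s^2\ge-a-2k\tr_{\omega_s}\omega .
\]
Also $-\Delta_su_s\ge\tr_{\omega_s}\omega-n$. So at a maximum of $\log|\varsigma|_s^2-(2k+1)u_s$ we have $\tr_{\omega_s}\omega\le C$, and hence $|\varsigma|_s\le C$. Since $u_s\ge-C$, it follows that $|\varsigma|_s^2\le Ce^{(2k+1)u_s}$ on $X$. By \eqref{uup}, $|dz|_s\le C$ on $B(y,\rho_3)$. Consequently
\begin{equation}\label{balls}
B_{\omega_s}(y,c)\subset B(y,\rho_3),\qquad c=c(n,\kappa,\rho,\rho_2,\rho_3)>0 .
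\end{equation}

Next we show that $\omega_s$ is noncollapsed at $y$, using an auxiliary Monge-Amp\`ere equation as in \cite{GS}. Take $D\subset B(y,\rho_2/4)$ as in Lemma \ref{volcap}, with radius comparable to $\rho_2$. By \eqref{balls}, a ball $B=B_{\omega_s}(y,c)$ of definite radius lies in the region to which that lemma applies. Let $S$ be the closed concentric ball of half the radius. Let $\chi_2$ be a cutoff supported in $B$, equal to $1$ on $S$, with $|\Delta_s\chi_2|\le C_2$.

Choose a smooth $G>0$ with $G\ge C_2^n$ on the support of $\chi_2$ and $\int_DG\,dV_s\le C\vol_sB$. Solve $(\ddb w)^n=G\omega_s^n$ on the strictly pseudoconvex set $D$, with $w$ psh and $w=0$ on $\partial D$. Since $\Delta_sw\ge nG^{1/n}$, the function $w+\chi_2$ is $\omega_s$-subharmonic. So $w\le-1$ on $S$, and the comparison principle gives $\capa(S,D)\le C\vol_sB$. Volume doubling, \eqref{uup} and Lemma \ref{volcap} now give
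\[
\vol_sB\le C\vol_sS\le C\vol S\le C(\vol_sB)^2 .
\]
Therefore $\vol_sB\ge c$.

(4) \emph{Integration along the deformation.} On the Stein manifold $D$, the metric $\omega_s$ is Einstein. It is also the curvature form of a metric on the trivial line bundle. By (3), Theorem \ref{linear} applies to a fixed multiple of $\omega_s$ at $y$. On $D$ we have $\beta=0$, $\Delta_s\dot u_s=a\dot u_s$ and $\dot u_s\ge0$. So Theorem \ref{linear} and the Cheng-Yau gradient and Harnack estimates give
\[
|\partial_s\omega_s|_{\omega_s}(y)=|\partial\bar\partial\dot u_s|_{\omega_s}(y)\le C\dot u_s(y).
\]
By \eqref{uup}, the integral of the right side over $s\in[0,\infty)$ is bounded. Hence $\omega_s$ is uniformly equivalent to $\omega_0$ at $y$, which proves \eqref{Vest}.
\end{proof}

Now we are ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Identify $U$ with $U'$. The maps given by (F3) on $X'$ are bounded and holomorphic on $U$, so they are Lipschitz for $\omega$ near $x$. Hence each $\omega'$-ball about $x$ contains an $\omega$-ball of controlled radius. The converse holds by symmetry.

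Let $\rho_1$ be as in Proposition \ref{deform}. By (F3) we can choose a holomorphic map $z$ on $U$, with controlled norm and $z(x)=0$, such that $\{|z|<1\}$ is relatively compact in both balls of radius $\rho_1/2$ about $x$. Fix a smooth convex increasing function $\chi$ which vanishes exactly on $(-\infty,0]$. For $b\in(1/4,1/2)$ put $H_b=\chi(|z|^2-b)$. These functions vanish on balls of definite size in both metrics.

Proposition \ref{deform} on $X$ and on $X'$ gives volume forms $V_{b,s}$ and $V'_{b,s}$. Both solve the equation in \eqref{Veq} with $H=H_b$. On a fixed neighborhood $B_*$ of $x$, they satisfy \eqref{Vest} for $\omega$ and for $\omega'$ respectively.

We claim that if $b<b'$ and $s'$ is given, then
\begin{equation}\label{interlace}
V'_{b',s'}\le V_{b,s}\quad\text{on }\{|z|^2\le b'\}\quad\text{for all large }s.
\end{equation}
On the boundary $H_b$ is a positive constant, so there the inequality follows from the lower bound in \eqref{Veq}. At an interior maximum of $\log(V'_{b',s'}/V_{b,s})$ we have
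\[
V'_{b',s'}=(\ddb\log V'_{b',s'})^n\le(\ddb\log V_{b,s})^n\le V_{b,s}.
\]
This proves the claim. It also holds with $X$ and $X'$ exchanged.

Choosing $b_1>b_2>\cdots>1/4$, and integers $s_i$ successively, we obtain on $B_*$ an increasing sequence
\[
V_{b_1,s_1}\le V'_{b_2,s_2}\le V_{b_3,s_3}\le V'_{b_4,s_4}\le\cdots .
\]
It is bounded, by \eqref{Veq} and \eqref{Vest}. If $V$ is its limit, then the current $\ddb\log V$ lies between $C^{-1}\omega$ and $C\omega$. It also lies between $C^{-1}\omega'$ and $C\omega'$. This proves (1).

(2) Identify the two germs, and let $z$ be a local embedding with $z(x)=0$. By (F3), $z$ is a limit of holomorphic maps $z_j$ on balls of a fixed radius $\rho$ in the manifolds $X_j\to Z$. The same holds for the manifolds converging to $Z'$. After multiplying $z$ by a constant, $\{|z|<1\}$ is as small as in part (1). Apply Proposition \ref{deform} on $X_j$ with $H=\chi(|z_j|^2-b)$.

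Fix $b$ and $s$. The proofs of \eqref{uup} and \eqref{balls} use only an upper bound for $sH$. So they hold on $B(x_j,3\rho_1/4)$, with constants depending on $s$ but not on $j$. Near a regular point of $Z$, take converging holomorphic coordinates on the $X_j$. By \eqref{balls} and the gradient estimate, $\omega_s$ is bounded below in these coordinates. Its volume form is bounded, so it is uniformly equivalent to the Euclidean metric. The Evans-Krylov theorem applied to \eqref{Veq} then gives bounds on all derivatives. We therefore obtain a limit $V_{b,s}$ on the regular part of $B(x,\rho_1/2)\subset Z$. It satisfies \eqref{Veq} and \eqref{Vest}, and $V_{b,s}/\omega^n$ is bounded. In the same way we obtain $V'_{b,s}$.

The ratio $\omega'^n/\omega^n$ is bounded above and below near $x$. Indeed, the limits of the sections in Lemma \ref{basic}(3) give two nowhere vanishing sections of a common power of the canonical bundle, and their quotient is a unit by normality. We take $\rho$ so small that this holds on the balls in question.

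Thus \eqref{interlace} again holds on the boundary for large $s$. Let $h\not\equiv0$ be a holomorphic function which vanishes on both metric singular sets, with $|h|\le1$. For $\eta>0$, the function $\log(V'_{b',s'}/V_{b,s})+\eta\log|h|^2$ attains its maximum at a regular point. The computation in part (1) shows that this maximum is nonpositive. Letting $\eta\to0$ proves \eqref{interlace}. The rest of the argument is unchanged.
\end{proof}

\section{Proof of Corollary \ref{cor}}

(1) The proof of \eqref{balls} uses only a lower Ricci bound for the second metric and a bound for the relative potential. It therefore applies to the pair $\omega,\omega'$ in either order. So the set $U=B_\omega(x,r_0)\cap B_{\omega'}(x,r_0)$ contains balls about $x$ of radius $\rho=\rho(n,\kappa,\sup|u|)$ in both metrics. Apply Theorem \ref{main}(1) to the identity map of $U$, at every $x\in X$.

(2) Multiplying a member of $\cK(n,\kappa)$ by a positive integer gives a member of $\cK(n,\kappa')$, with $\kappa'=\kappa'(n,\kappa)$. So every tangent cone of a limit space is itself a limit space, and Theorem \ref{main}(2) applies.\qed

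\end{document}
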